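\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\interior}{int}

\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
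\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\numberwithin{equation}{section}

\begin{document}

\title{A convex co-compact projective linear group which is not CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a torsion-free subgroup of $\PGL_{54}(\Rb)$ which acts convex co-compactly on a properly convex domain, but does not act properly and co-compactly on any $\CAT(0)$ space. Zariski dense examples exist in $\PGL_d(\Rb)$ for every $d \geq 55$.
\end{abstract}

\maketitle

\section{Introduction}

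A properly convex domain $\Omega \subset \Pb(\Rb^d)$ carries a natural metric $H_\Omega$, the Hilbert distance, which is invariant under the group $\Aut(\Omega)$ of projective transformations preserving $\Omega$. For an ellipsoid this is the Klein model of real hyperbolic space, and for no other domain is the metric $\CAT(0)$~\cite{KS58}. Nevertheless, the groups which act co-compactly on convex subsets of $\Omega$ have a great deal in common with groups of non-positive curvature. The standard class of such groups is due to Danciger--Gu\'eritaud--Kassel.

\begin{definition}\cite{DGK17}\label{defn:cc}
Let $\Lambda \leq \Aut(\Omega)$ be an infinite discrete group. Write $\Lc_\Omega(\Lambda)$ for the set of points of $\partial\Omega$ at which some $\Lambda$-orbit in $\Omega$ accumulates, and $\Cc_\Omega(\Lambda)$ for the part of its convex hull lying in $\Omega$. The group $\Lambda$ is \emph{convex co-compact} if $\Lambda \backslash \Cc_\Omega(\Lambda)$ is non-empty and compact.
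\end{definition}

One of the basic structure theorems for these groups is a flat torus theorem, in which simplices take the place of Euclidean flats.

\begin{theorem}[Islam--Zimmer~\cite{IZ21}]\label{thm:IZ}
Each maximal Abelian subgroup of a convex co-compact group $\Lambda \leq \Aut(\Omega)$ acts co-compactly on a properly embedded simplex in $\Cc_\Omega(\Lambda)$.
\end{theorem}

There are also projective versions of higher rank rigidity~\cite{Z23}, of the theory of isolated flats~\cite{IZ23}, and of the equivalence between Morse and contracting geodesics~\cite{IW24}. Each of these was proved from scratch. The simplest explanation for the analogy would be that the groups act on some other space which really is $\CAT(0)$. Recall that a group is \emph{$\CAT(0)$} if it acts properly and co-compactly by isometries on a $\CAT(0)$ space.

\begin{question}\label{qn:main}
Is every convex co-compact subgroup of $\PGL_d(\Rb)$ a $\CAT(0)$ group?
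\end{question}

The symmetric space of $\PGL_d(\Rb)$ is of no help here: when $d \geq 3$, a Zariski dense discrete group acting co-compactly on one of its convex subsets is a lattice~\cite{KL06,Q05}. On the other hand, the answer is yes for the main families of examples, such as the reflection groups of~\cite{DGKLM21} (by~\cite{M88}) and the 3-manifold groups of~\cite{B06} (by~\cite{L95}).

Our main result is that the answer is no in general.

\begin{theorem}\label{thm:main}(see Section~\ref{sec:pf_of_main})
There exist a properly convex domain $\Omega \subset \Pb(\Rb^{54})$ and a torsion-free convex co-compact group $\Lambda \leq \Aut(\Omega)$ which is not $\CAT(0)$.

Moreover, if $\Omega' \supset \Omega$ is a properly convex domain, then no discrete subgroup of $\Aut(\Omega')$ containing $\Lambda$ is $\CAT(0)$.
\end{theorem}

\begin{corollary}\label{cor:Zariski}(see Section~\ref{sec:pf_of_main})
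For every $d \geq 55$ there is a torsion-free Zariski dense convex co-compact subgroup of $\PGL_d(\Rb)$ which is not $\CAT(0)$.
\end{corollary}

\begin{remark} \
\begin{enumerate}
\item By~\cite{DGK17}, $\Lambda$ is the fundamental group of a compact properly convex projective manifold with strictly convex boundary. This manifold is not homotopy equivalent to any compact locally $\CAT(0)$ space. In particular, Theorem~\ref{thm:IZ} cannot be obtained by applying the classical flat torus theorem to some $\CAT(0)$ model of the group.
\item Only co-compactness fails. The group $\Lambda$ acts properly on the symmetric space of $\PGL_{54}(\Rb)$, with quasi-isometrically embedded orbits~\cite[Theorem 1.16]{DGK17}.
\item We do not settle Question~\ref{qn:main} for word hyperbolic groups or for groups acting co-compactly on the whole domain. Nor do we determine whether some finite index subgroup of $\Lambda$ is $\CAT(0)$.
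\end{enumerate}
\end{remark}

The proof has two parts. The first is a purely algebraic condition which forces a short closed geodesic in the boundary of any $\CAT(0)$ model. We write $C_\Lambda(a)$ for the centralizer of $a$ in $\Lambda$.

\begin{theorem}\label{thm:hexagon}(see Section~\ref{sec:hexagons})
Suppose that $c > 1/2$ and that a group $\Lambda$ contains elements $a_i$ of infinite order, $i \in \Zb/6\Zb$, such that for every $i$:
\begin{enumerate}
\item $a_i$ commutes with $a_{i+1}$,
\item $C_\Lambda(a_i)/\ip{a_i}$ is word hyperbolic, and in this quotient $a_{i-1}^k = a_{i+1}^l$ only when $k=l=0$, and
\item every homomorphism $f : C_\Lambda(a_i) \to \Rb$ satisfies $f(a_{i\pm1}) = c f(a_i)$.
\end{enumerate}
Then $\Lambda$ is not $\CAT(0)$.
\end{theorem}

The second and longer part is the construction of a convex co-compact group satisfying this condition with $c=3/5$. The idea is the following. Let $\Zb^2$ act co-compactly on a triangle, and suppose that one edge of the triangle is a chord of a two-dimensional face of $\Omega$. The stabilizer of the face is a central extension of a surface orbifold group, and the chord projects to a closed geodesic in the orbifold. When this geodesic is null-homologous, condition (3) holds with a constant which is determined by the three eigenvalues of its holonomy. For a hyperbolic structure the constant is $1/2$. A convex projective structure allows the eigenvalues $e^{-3t}, e^{t}, e^{2t}$, and then the constant is $3/5$. We arrange this along two edges of the triangle, and use two reflections whose product has order three to close up six copies of the triangle into a hexagon. The two faces span a subspace of dimension five. The other 49 dimensions allow both stabilizers to act on the same vector space.

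Several ingredients come from earlier work. Forcing angles between commuting elements is a classical way to rule out $\CAT(0)$ actions, see Gersten~\cite{G94} and Kapovich--Leeb~\cite{KL96}. Short loops in $\CAT(1)$ spaces are a standard obstruction, and appear for complexes built from Weyl chambers in Brady--McCammond~\cite{BM10}. Cones over convex domains, with stabilizers of the above type, occur in the work of Blayac--Viaggi~\cite{BV25}. Our planar representation uses positivity as in Fock--Goncharov~\cite{FG07}, our amalgam is in the spirit of the combination theorems in~\cite{DGK24}, and the reflections are handled by Vinberg's theory~\cite{V71}. An Artin group and a word hyperbolic group which are not $\CAT(0)$ were recently announced in~\cite{O26a,O26b}. To our knowledge neither is known to be convex co-compact, and we do not use them.

\subsection{Outline of the paper}
Section~\ref{sec:notation} introduces the vector space and the cones used throughout. Theorem~\ref{thm:hexagon} is proved in Section~\ref{sec:hexagons}, which is independent of the other sections.

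The group is built in three steps. Section~\ref{sec:plane} studies a representation of $\Zb/2 * \Zb/5$ in dimension three. Section~\ref{sec:amalgam} extends its restriction to a subgroup to dimension 54 and forms an amalgam. Section~\ref{sec:reflections} adds the reflections. We prove in Section~\ref{sec:cc} that the resulting group is convex co-compact, and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:Zariski} in Section~\ref{sec:pf_of_main}.

\section{Some notation}\label{sec:notation}

Let $V = \Rb^{54}$, with basis $v_0,\dots,v_{53}$. The coordinates of $u \in V$ are denoted by $u_j$. We give each basis vector a \emph{weight} $(x_j,y_j) \in [0,1]^2$ according to the following table, in which every entry on the right stands for one basis vector.
\begin{align*}
\begin{array}{c|l}
20x_j & 20y_j \\ \hline
0 & 0,\ 16,\ 20 \\
3 & (3,3,13,16,16) \text{ twice} \\
5 & (5,9,9,9,13) \text{ three times} \\
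9 & (5,5,5,9,9) \text{ three times} \\
13 & (3,3,5,5,5) \\
16 & (0,3,3,3,3) \\
20 & 0
\end{array}
\end{align*}
The basis is numbered so that $v_0,v_1,v_2,v_3,v_4$ have the weights
\begin{align*}
(0,0), \quad (1,0), \quad (0,1), \quad (0,4/5), \quad (4/5,0).
\end{align*}
The following properties can be read off from the table.

\begin{observation}\label{obs:weights} \
\begin{enumerate}
\item The multiset of weights is symmetric under $(x,y) \mapsto (y,x)$.
\item $x_j+y_j<1$ unless $j \in \{1,2\}$.
\item In each of the ten 5-tuples, and in the first and last rows, the mean of $y_j$ is $\frac35(1-x_j)$.
\end{enumerate}
By (1) and (3), the mean of all the $x_j$, and of all the $y_j$, is $3/8$.
\end{observation}

Let $V_x$ be the span of the $v_j$ with $x_j=x$. Thus $V_1 = \Rb v_1$, and $V_0$ has the basis $v_0,v_3,v_2$, which we always take in this order. Let $\pi : V \to V_0$ be the coordinate projection. Fix an involution $\sigma \in \GL(V)$ which permutes the basis and sends each vector of weight $(x,y)$ to one of weight $(y,x)$. It fixes $v_0$ and exchanges $v_1$ with $v_2$ and $v_3$ with $v_4$.

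Define one-parameter subgroups of $\SL(V)$ by
\begin{align*}
g_1^s v_j = 32^{s(x_j-3/8)}v_j, \qquad g_2^s v_j = 32^{s(y_j-3/8)}v_j.
\end{align*}
They generate a group $T \cong \Rb^2$, and $\sigma g_1^s\sigma = g_2^s$. Put
\begin{align*}
A = \ip{g_1,g_2} \cong \Zb^2, \qquad \overline{A} = \ip{A,\sigma}.
\end{align*}

When $u_0,u_1,u_2 \geq 0$, define
\begin{align*}
m_j(u) = u_0^{1-x_j-y_j}u_1^{x_j}u_2^{y_j}, \qquad \Phi(u) = u_0^{1/4}u_1^{3/8}u_2^{3/8}, \qquad \ell(u) = u_0+u_1+u_2,
\end{align*}
with the convention $0^0=1$. We regard $\ell$ as a linear form on $V$. Each $m_j$ is concave and homogeneous of degree one, and $T$ scales it by the same factor as $u_j$. On the coordinates $u_0,u_1,u_2$, the group $T$ acts as the group of all positive diagonal matrices preserving $\Phi$. Since $A$ is co-compact in $T$, there is $C_A \geq 1$ with
\begin{align}\label{eq:CA}
\Phi(u) \leq \inf_{a \in A} \ell(au) \leq C_A\Phi(u).
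\end{align}

For $\beta_- \leq 0 \leq \beta_+$ and $\beta \geq 0$, let $K(\beta_-,\beta_+;\beta)$ be the set of $u \in V$ such that
\begin{align*}
u_0,u_1,u_2 \geq 0, \qquad \beta_- m_3(u) \leq u_3 \leq \beta_+ m_3(u), \qquad \abs{u_j} \leq \beta m_j(u) \ \text{ for } j \geq 4.
\end{align*}
This is a closed $T$-invariant convex cone, on which $\ell$ is comparable to a norm. Fix $\delta = 10^{-7}$ and $\kappa = 1-10\delta$. Four of these cones will be used constantly:
\begin{align*}
\Bc &= K(-4,4;4), & \Nc &= K(-\kappa,4;4), \\
\Ec &= K(-1-\delta,0;\delta), & \Ec' &= K(-2,0;1/2).
\end{align*}
Notice that $\sigma\Bc=\Bc$, $\Ec \subset \Ec' \subset \Bc$, and $\sigma\Ec' \subset \Nc \subset \Bc$. One can think of $\Nc$ as a neighborhood of the triangle spanned by $v_0,v_1,v_2$, and of $\Ec$ as a thin neighborhood of half of a cone with apex $v_1$ over a domain in $\Pb(V_0)$.

\section{Short hexagons}\label{sec:hexagons}

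This section contains the proof of Theorem~\ref{thm:hexagon}. Suppose for a contradiction that $\Lambda$ acts properly and co-compactly on a $\CAT(0)$ space $X$. Then $X$ is proper, and each $a_i$ is a hyperbolic isometry. Let $\abs{a_i}>0$ be its translation length and $\xi_i \in \partial X$ the forward endpoint of its axes. With the angular metric $\angle$, the boundary $\partial X$ is a $\CAT(1)$ space~\cite[II.9.13]{BH99}.

\begin{lemma}
Let $\vartheta = \arccos c$. For every $i$ we have $\angle(\xi_i,\xi_{i+1}) = \vartheta$ and $\angle(\xi_{i-1},\xi_{i+1}) = 2\vartheta$.
\end{lemma}

\begin{proof}
The minimal set of $a_i$ is a convex subset which splits as $\Min(a_i) = Y \times \Rb$. The centralizer preserves this splitting and acts on $\Rb$ by translations~\cite[II.6.8]{BH99}. This defines a homomorphism $f : C_\Lambda(a_i) \to \Rb$ with $f(a_i) = \abs{a_i}$. The centralizer acts co-compactly on $\Min(a_i)$ by a theorem of Ruane~\cite[Theorem 3.2]{R01}. So $C_\Lambda(a_i)/\ip{a_i}$ acts properly and co-compactly on $Y$, and $Y$ is Gromov hyperbolic.

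By condition (2), $a_{i-1}$ and $a_{i+1}$ act on $Y$ as hyperbolic isometries with distinct forward endpoints. Let $Y_0 \subset Y$ be a geodesic line joining these endpoints. The boundary circle of the flat plane $Y_0 \times \Rb$ contains $\xi_{i-1},\xi_i,\xi_{i+1}$, with $\xi_{i-1}$ and $\xi_{i+1}$ on opposite sides of $\xi_i$. Further,
\begin{align*}
\abs{a_{i\pm1}}\cos\angle(\xi_i,\xi_{i\pm1}) = f(a_{i\pm1}) = c\abs{a_i}.
\end{align*}
The same equation with the roles of $i$ and $i+1$ exchanged shows that $\cos\angle(\xi_i,\xi_{i+1}) = c$. Since $2\vartheta<\pi$ and the boundary circle of a flat plane is isometrically embedded in $\partial X$, the second equality follows.
\end{proof}

By the lemma, the segments $[\xi_i,\xi_{i+1}]$ form a closed local geodesic in $\partial X$. Its two halves are local geodesics from $\xi_0$ to $\xi_3$ of length $3\vartheta<\pi$, and they are distinct since $\xi_1 \neq \xi_{-1}$. In a $\CAT(1)$ space, local geodesics of length less than $\pi$ are geodesics and are determined by their endpoints~\cite[II.1.4]{BH99}. This contradiction proves Theorem~\ref{thm:hexagon}. \qed

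\section{A representation in dimension three}\label{sec:plane}

Here we deform a Hecke group so that its cusp opens into a short closed geodesic with eigenvalues $e^{-3\epsilon},e^{\epsilon},e^{2\epsilon}$. We then estimate the matrices of the group in an eigenbasis of this geodesic.

\subsection{Normal forms}
Let $\Theta = \ip{S,U : S^2=U^5=1}$. Put $P_i = U^iS$ for $1 \leq i \leq 4$, and $P=P_1$. Then
\begin{align}\label{eq:identities}
P_{i}^{-1} = SP_{5-i}S \quad (1 \leq i \leq 4), \qquad P_{i+1} = PSP_i = P_iSP \quad (1 \leq i \leq 3).
\end{align}
A \emph{word} is a product, possibly empty, of the letters $P_1,\dots,P_4$. It is \emph{admissible} if it neither begins with $P_4$ nor ends with $P_1$. The \emph{blocks} of a word $w$ are its maximal subwords of the form $P_1^k$ or $P_4^k$, together with the individual letters $P_2$ and $P_3$. Let $\nu(w)$ be the number of blocks.

Call $\gamma \in \Theta$ \emph{reduced} if $\gamma = P^kSwP^l$ with $w$ admissible and $\abs{k},\abs{l} \leq 1$. We fix one such expression for each reduced element and write $\nu(\gamma) = \nu(w)$.

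\begin{lemma}\label{lem:words} \
\begin{enumerate}
\item Every $\gamma \in \Theta \setminus \ip{P}$ has the form $P^kSwP^l$ with $w$ admissible.
\item The inverse of a reduced element is reduced.
\item Suppose $\gamma_n \in \Theta$ and the cosets $\ip{P}\gamma_n$ are distinct. After passing to a subsequence,
\begin{align*}
\gamma_n = P^{k_n}Sw_nP^{l_n}\gamma_*
\end{align*}
with $w_n$ admissible and $\gamma_*$ fixed, where either $\abs{l_n} \to \infty$, or $\nu(w_n) \to \infty$ and $\gamma_*=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\gamma = S^iwS^{i'}$ with $w$ a word. The relations $P_4S = SP^{-1}$ and $P_kS = P_{k+1}P^{-1}$ for $k \leq 3$ let us assume, after multiplying on the right by a power of $P$, that $i'=0$. If $i=0$, delete the initial letters $P_1$ and rewrite the next letter as $P_k = PSP_{k-1}$. So the double coset of $\gamma$ contains an element $Sw$. Finally, delete the initial letters $P_4$ using $SP_4 = P^{-1}S$, and delete the final letters $P_1$.

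(2) By Equation~\eqref{eq:identities}, $(SP_{i_1}\cdots P_{i_m})^{-1} = SP_{5-i_m}\cdots P_{5-i_1}$.

(3) Write $\gamma_n = P^{k_n}Sw_nP^{l_n}$ as in (1). The pairs $(w_n,l_n)$ are distinct, and we are done if $l_n$ or $\nu(w_n)$ is unbounded. Otherwise we can assume that $l_n$ is constant and that $w_n = w_n'P_i^{m_n}w''$, where $w''$ is fixed, $P_i^{m_n}$ is a block, and $m_n \to \infty$. If $i=1$, then $w_n'$ is admissible and we are done. If $i=4$, then $P_4^{m_n} = SP^{-m_n}S$ and $w_n' = w_n'''P_k$ with $k \leq 3$. So
\begin{align*}
Sw_n'P_4^{m_n} = Sw_n'''P_{k+1}P^{-m_n-1}S.
\end{align*}
The word $w_n'''P_{k+1}$ is admissible unless it equals $P_4$, in which case we use $SP_4=P^{-1}S$.
\end{proof}

\subsection{The matrices}
Let $\epsilon>0$ be small and let $\varphi = (1+\sqrt5)/2$. Until $\epsilon$ is fixed in Section~\ref{sec:amalgam}, the constants $c$ and $C$ and those implicit in $O(\cdot)$ do not depend on $\epsilon$ or on the group elements. On $\Rb^3$, with coordinates $\zeta_1,\zeta_2,\zeta_3$, set
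\begin{align*}
S = \begin{pmatrix} 0&0&1 \\ 0&-1&0 \\ 1&0&0 \end{pmatrix}, \qquad
P = \begin{pmatrix} e^{2\epsilon} & \xi & \varphi+e^{\epsilon} \\ 0 & e^{\epsilon} & \varphi \\ 0&0& e^{-3\epsilon} \end{pmatrix}, \qquad U = PS,
\end{align*}
where $\xi = 1+e^{\epsilon}+(e^{2\epsilon}+e^{-\epsilon})/\varphi$. The characteristic polynomial of $U$ is
\begin{align*}
t^3-\varphi t^2+\varphi t-1 = (t-1)\big(t^2-2\cos(2\pi/5)\,t+1\big),
\end{align*}
so $U^5=1$ and we obtain a representation $\Theta \to \SL_3(\Rb)$.

When $\epsilon=0$, the matrices $P_1,\dots,P_4$ are the symmetric squares of
\begin{align*}
\begin{pmatrix} 1&\varphi\\0&1 \end{pmatrix}, \quad \begin{pmatrix} \varphi&\varphi\\1&\varphi \end{pmatrix}, \quad \begin{pmatrix} \varphi&1\\\varphi&\varphi \end{pmatrix}, \quad \begin{pmatrix} 1&0\\\varphi&1 \end{pmatrix}.
\end{align*}
For every $\epsilon$, the matrix $P_4 = SP^{-1}S$ is lower triangular with diagonal $(e^{3\epsilon},e^{-\epsilon},e^{-2\epsilon})$. So for small $\epsilon$, the entries of $P_2$ and $P_3$, the entries of $P_1$ on or above the diagonal, and the entries of $P_4$ on or below the diagonal are all bounded between two positive constants.

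Let $\Oc = \{\zeta_1,\zeta_2,\zeta_3 \geq 0\}$ and write $\abs{u} = \zeta_1(u)+\zeta_2(u)+\zeta_3(u)$ for $u \in \Oc$. There is $c_0 \in (0,1/3]$ such that every $u \in P_i\Oc$ satisfies
\begin{align}\label{eq:octant}
\zeta_1(u) \geq c_0\abs{u} \ \text{ if } i \neq 4, \qquad \zeta_3(u) \geq c_0\abs{u} \ \text{ if } i \neq 1.
\end{align}
Put $\lambda(P_1) = e^{2\epsilon}$, $\lambda(P_4) = e^{3\epsilon}$, $\lambda(P_2)=\lambda(P_3)=1$, and extend $\lambda$ multiplicatively to words.

\begin{lemma}\label{lem:growth}
There is $\theta>1$, independent of $\epsilon$, with the following property. Let $w$ be a word and $u \in \Oc$. Assume that $\zeta_3(u) \geq c_0\abs{u}$ if $w$ ends with $P_1$, and that $\zeta_1(u) \geq c_0\abs{u}$ if $w$ ends with $P_4$. Then
\begin{align*}
\abs{wu} \geq \theta^{\nu(w)}\lambda(w)\abs{u}.
\end{align*}
\end{lemma}

\begin{proof}
By Equation~\eqref{eq:octant} and induction, we can assume that $w$ is a single block. The column sums of $P_2$ and $P_3$ exceed $2$. The column sums of $P_1/\lambda(P_1)$ are at least $1,1,2$, so $\abs{P_1^ku} \geq (1+c_0)\lambda(P_1^k)\abs{u}$ for $k \geq 1$. Finally, $P_4/\lambda(P_4)$ preserves $\zeta_1$ and has column sums at least $2,1,e^{-5\epsilon}$. So $u^{(k)} = P_4^ku/\lambda(P_4^k)$ satisfies
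\begin{align*}
\big|u^{(k+1)}\big| \geq e^{-5\epsilon}\big|u^{(k)}\big|+c_0\abs{u}.
\end{align*}
When $\epsilon$ is small, induction gives $|u^{(k)}| \geq (1+c_0/2)\abs{u}$ for all $k \geq 1$.
\end{proof}

We now identify $V_0$ with $\Rb^3$ by letting $v_0,v_3,v_2$ be the eigenvectors of $P$ with eigenvalues $e^{-3\epsilon},e^{\epsilon},e^{2\epsilon}$ and first coordinates $1/5,1,4/5$. Up to a factor $1+O(\epsilon)$ in the second and third coordinates, they are
\begin{align}\label{eq:eigenvectors}
v_0 = \Big(\frac15,\,-\frac{\epsilon}{2\varphi},\,\frac{2\epsilon^2}{\varphi^2}\Big), \qquad v_3 = \Big(1,\,-\frac{\epsilon}{2\varphi},\,0\Big), \qquad v_2 = \Big(\frac45,\,0,\,0\Big).
\end{align}
Notice that $P$ acts on $V_0$ as an element of $T$.

\begin{proposition}\label{prop:matrix}
In the basis $v_0,v_3,v_2$, every reduced element $\gamma = P^kSwP^l$ has matrix
\begin{align*}
\mu(\gamma)\left[ \begin{pmatrix} 1\\-1\\1 \end{pmatrix} \begin{pmatrix} \frac15 & 1 & \frac45 \end{pmatrix} + O(\epsilon) \right],
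\end{align*}
where $\mu(\gamma) \geq c\,\epsilon^{-2}\theta^{\nu(w)}\lambda(w)$.
\end{proposition}

\begin{proof}
In this basis $P = 1+O(\epsilon)$, so we can assume $\gamma = Sw$. Let $w_{11}$ be the upper left entry of $w$ in the coordinates $\zeta$. It is also the lower left entry of $\gamma$. Since $w$ is admissible, its first letter has positive first row and its last letter has positive first column. Hence $w_{11}$ is at least a constant times the sum of all the entries of $w$. Applying Lemma~\ref{lem:growth} to $(1,1,1)$ gives $w_{11} \geq c\,\theta^{\nu(w)}\lambda(w)$.

Inverting Equation~\eqref{eq:eigenvectors} shows that every $u \in V_0$ satisfies
\begin{align*}
(u_0,u_3,u_2) = \frac{\varphi^2}{2\epsilon^2}\Big( \zeta_3(u)\,(1,-1,1)+O(\epsilon)\max_i\abs{\zeta_i(u)} \Big).
\end{align*}
Further, $v_0,v_3,v_2$ are within $O(\epsilon)$ of $\frac15,1,\frac45$ times $(1,0,0)$. So the proposition holds with $\mu(\gamma) = \varphi^2w_{11}/(2\epsilon^2)$.
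\end{proof}

By Lemma~\ref{lem:words} and Proposition~\ref{prop:matrix}, no element outside $\ip{P}$ is diagonal in this basis. In particular the representation is faithful.

\subsection{The invariant cone}
Consider the closed $\Theta$-invariant convex cone
\begin{align*}
F = \{ u \in V_0 : (\gamma u)_0 \geq 0 \text{ and } (\gamma u)_2 \geq 0 \text{ for all } \gamma \in \Theta\}
\end{align*}
and the $P$-invariant function $\Phi_0(u) = u_0^{2/5}u_2^{3/5}$.

\begin{lemma}\label{lem:F}
For small $\epsilon$ and $u \in V_0$, the following hold.
\begin{enumerate}
\item If $u_0,u_2 \geq 0$ and $u_3 \geq -m_3(u)/2$, then $u \in F$.
\item If $u \in F$, then $u_3 \geq -(1+\delta)m_3(u)$.
\item If $\Theta u \subset \Bc$ and $\inf_{\gamma \in \Theta}\Phi_0(\gamma u)>0$, then $u \in \interior F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The hypothesis is $P$-invariant. Since $m_3(u) \leq (u_0+4u_2)/5$, it implies
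\begin{align*}
\tfrac15u_0+u_3+\tfrac45u_2 \geq \tfrac1{15}(u_0+\abs{u_3}+u_2).
\end{align*}
Now apply Lemma~\ref{lem:words} and Proposition~\ref{prop:matrix}.

(2) By (1), $F$ has non-empty interior, so we can assume $u_0,u_2>0$. After applying a power of $P$, we have $u_0/u_2 = 1+O(\epsilon)$. Then the inequality $(Su)_0 \geq 0$ and Proposition~\ref{prop:matrix} give $m_3(u)+u_3 \geq -C\epsilon\,(m_3(u)+\abs{u_3})$, which suffices.

(3) Clearly $u \in F$. Since $\zeta_3$ is a positive multiple of the coordinate $u_0$ and $\zeta_1 = \zeta_3\circ S$, we have $F \subset \Oc \cup S\Oc$. So we can assume $u \in \Oc$.

The form $\zeta_2$ vanishes on $v_2$ and $U^4v_2$ and is positive on $Uv_2,U^2v_2,U^3v_2$. Hence
\begin{align*}
Q = \{ \zeta_2\circ U^i \geq 0 \text{ for all } i\}
\end{align*}
is the cone over a convex pentagon with vertices $U^iv_2$, and $Q \subset F$ by (1). The cones $Q$ and $SQ$ lie on opposite sides of a common facet. So every point of $Q$ which is not a multiple of a vertex lies in $\interior F$. As $\Phi_0(v_2)=0$, we are done if some translate of $u$ lies in $Q$.

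Otherwise, $U^{-i}u \in S\Oc$ for some $1 \leq i \leq 4$, that is, $u \in P_i\Oc$. Repeating this step produces an infinite sequence of letters such that $w^{-1}u \in \Oc$ for each of its initial words $w$. If the sequence had infinitely many blocks, then Lemma~\ref{lem:growth} would give translates of $u$ converging to $0$, contrary to the hypothesis. So it is eventually constant, equal to $P_1$ or $P_4$.

In the first case some translate $u'$ of $u$ has $\zeta_2(P^{-k}u') \geq 0$ for all $k \geq 0$. By Equation~\eqref{eq:eigenvectors} this forces $u'_0 \leq 0$, which is again impossible. In the second case, since $P_4^{-k} = SP^kS$, some translate $u'$ has $\zeta_2(P^ku') \leq 0$ for all $k \geq 0$. This forces $u'_3 \geq 0$. Since $u'_0,u'_2>0$, part (1) implies that $u' \in \interior F$.
\end{proof}

\section{The amalgam}\label{sec:amalgam}

\subsection{Extending the representation}
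Let $b_1=U$ and $b_2=SUS$. They generate an index two subgroup $H_0 \cong \Zb/5*\Zb/5$ of $\Theta$. Notice that $b_1^ib_2^k = P_iP_k$ for $1 \leq i,k \leq 4$. Put $h=b_1b_2=P^2$.

Let $N \equiv 1 \pmod{20}$ be a large integer and take $\epsilon = (\log2)/(2N)$. The element $(g_1^{3/5}g_2)^{1/N} \in T$ multiplies $v_j$ by
\begin{align}\label{eq:h}
\exp\big(10\epsilon\,(y_j-\tfrac35(1-x_j))\big).
\end{align}
So it agrees with $h$ on $V_0$, is trivial on $V_1$, and by Observation~\ref{obs:weights} has determinant one on the span of each 5-tuple.

We extend the action of $H_0$ from $V_0$ to $V$ as follows. The action on $V_1$ is trivial. On the span of each 5-tuple, $b_1$ permutes the five basis vectors cyclically and $b_2$ acts by $b_1^{-1}(g_1^{3/5}g_2)^{1/N}$. The latter is a monomial matrix, associated to a 5-cycle, whose non-zero entries have product one. So it has order five. From now on we view $H_0$ as a subgroup of $\SL(V)$. It preserves each $V_x$, so it commutes with $g_1^s$, and
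\begin{align*}
h^N = g_1^{3/5}g_2.
\end{align*}

For $0<x<1$, let $\norm{\cdot}_x$ denote the operator norm on $V_x$ associated to the supremum norm.

\begin{lemma}\label{lem:domination}
If $\gamma \in H_0$ is reduced and $0<x<1$, then
\begin{align*}
\norm{\gamma}_x \leq C\epsilon^{2/5}\theta^{-\nu(\gamma)/10}\mu(\gamma)^{1-x}.
\end{align*}
\end{lemma}

\begin{proof}
Since $0 \leq y_j \leq 1-x_j$, Equation~\eqref{eq:h} gives
\begin{align*}
\norm{P_1^2}_x = \norm{h}_x \leq \lambda(P_1^2)^{1-x}, \qquad \norm{P_4^2}_x = \norm{b_1^{-1}h^{-1}b_1}_x \leq \lambda(P_4^2)^{1-x}.
\end{align*}
Also, $b_1^{\pm1}$ and $b_2^{\pm1}$ have norm at most $e^{6\epsilon}$. Let $\gamma = P^kSwP^l$. Deleting at most one letter from each end of $w$ leaves a word $w_0$ of even length with $\gamma = \gamma'w_0\gamma''$, where $\gamma',\gamma'' \in H_0$ have bounded length. Group the letters of $w_0$ into consecutive pairs. At most $\nu(w)$ of these pairs differ from $P_1^2$ and $P_4^2$. So
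\begin{align*}
\norm{\gamma}_x \leq e^{C\epsilon(\nu(w)+1)}\lambda(w)^{1-x}.
\end{align*}
The lemma follows from Proposition~\ref{prop:matrix}, since $1-x \geq 1/5$.
\end{proof}

\begin{proposition}\label{prop:contraction}
For large $N$ the following holds. If $\gamma \in H_0$ is reduced, $u \in \Bc$, and $u_3 \geq -\kappa(u_0+4u_2)/5$, then $\gamma u \in \Ec$ and
\begin{align*}
(\gamma u)_0,\ (\gamma u)_2 \geq \delta\mu(\gamma)(u_0+u_2).
\end{align*}
Moreover, $\delta\mu(\gamma) \geq \max\{9,(2C_A)^{8/5}\}$.
\end{proposition}

\begin{proof}
Let $J = \frac15u_0+u_3+\frac45u_2$. Then $J \geq 2\delta(u_0+u_2)$ and $\abs{u_3} \leq 4(u_0+u_2)$. By Proposition~\ref{prop:matrix}, each of $(\gamma u)_0$, $-(\gamma u)_3$, $(\gamma u)_2$ equals $\mu(\gamma)J(1+O(\epsilon))$. This gives the stated lower bound and shows that $-(1+\delta)m_3(\gamma u) \leq (\gamma u)_3 \leq 0$.

If $j \geq 4$ and $x=x_j$, then $0<x<1$. Since $u \in \Bc$ and $(\gamma u)_1=u_1$,
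\begin{align}\label{eq:thin}
\abs{(\gamma u)_j} \leq 4\norm{\gamma}_x(u_0+u_2)^{1-x}u_1^x \leq 4\delta^{-1}\norm{\gamma}_x\,\mu(\gamma)^{x-1}m_j(\gamma u).
\end{align}
By Lemma~\ref{lem:domination} this is at most $\delta m_j(\gamma u)$ when $\epsilon$ is small. The last assertion follows from $\mu(\gamma) \geq c\,\epsilon^{-2}$.
\end{proof}

For the rest of the paper, fix $N$ large enough that all of the preceding results hold.

\subsection{The group $L$}
Write $N=4m+1$ and consider the $m$ cycles $(4i-3,\dots,4i+1)$ of length five. Let $b_1$ act on $\{1,\dots,N\}$ by the product of those with $i$ odd, and $b_2$ by the product of those with $i$ even. Consecutive cycles share exactly one point, so $h$ acts as an $N$-cycle. Let $H \leq H_0$ be the stabilizer of a point. Then
\begin{align*}
H_0 = \ip{h}H, \qquad \ip{h} \cap H = \ip{h^N}.
\end{align*}
Let $\chi : H_0 \to \Rb/\Zb$ be the homomorphism with $\chi(b_1)=\chi(b_2)=1/5$, and define
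\begin{align*}
L = \{ g_1^s\gamma : \gamma \in H,\ s \equiv \chi(\gamma) \bmod \Zb\}.
\end{align*}
The number $s$ is determined by the action on $V_1$, so $L$ is a central extension of $H$ by $\ip{g_1}$. Since $\chi(h^N) = 2/5$, the group $L$ contains $g_2 = g_1^{-3/5}h^N$, and $A$ is the preimage of $\ip{h^N}$ in $L$. Notice also that $H_0 \subset TL$.

\begin{lemma}\label{lem:L}
$L$ is torsion-free, and every homomorphism $f : L \to \Rb$ satisfies $f(g_2) = -\frac35f(g_1)$.
\end{lemma}

\begin{proof}
If $g_1^s\gamma \in L$ has finite order, then $s=0$. So $\chi(\gamma)=0$ and $\gamma$ is conjugate in $H_0$ to a power of $b_1$ or $b_2$. Hence $\gamma=1$.

Given $f$, the homomorphism $g_1^s\gamma \mapsto f(g_1^s\gamma)-sf(g_1)$ descends to a homomorphism $f' : H \to \Rb$. Its transfer $H_0 \to \Rb$ is zero, because $H_0$ is generated by elements of finite order. Since $h$ permutes the cosets of $H$ transitively, the value of the transfer at $h$ is $f'(h^N) = f(g_2)+\frac35f(g_1)$.
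\end{proof}

\subsection{Ping-pong}
Let $G = \ip{L,\sigma}$. Every $\omega \in G \setminus \overline{A}$ can be written as
\begin{align}\label{eq:normal_form}
\omega = \sigma^{i}\,\psi_n\,\sigma\,\psi_{n-1} \cdots \sigma\,\psi_1\,\sigma^{i'}
\end{align}
with $n \geq 1$, $i,i' \in \{0,1\}$, and $\psi_1,\dots,\psi_n \in L \setminus A$.

\begin{lemma}\label{lem:ping_pong} \
\begin{enumerate}
\item If $\psi \in L \setminus A$ and $u \in \Nc$, then $\psi u \in \Ec$ and $\Phi(\psi u) \geq 2C_A\Phi(u)$.
\item If $\omega$ is given by Equation~\eqref{eq:normal_form}, then there is $k>0$ such that every $u \in \Nc \cap \sigma\Nc$ satisfies
\begin{align*}
\omega u \in \Ec \cup \sigma\Ec, \qquad \Phi(\omega u) \geq 2\Phi(u), \qquad (\omega^{\pm1}u)_0 \geq 9k^{\pm1}u_0.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:words}, $\psi = t\gamma t'$ with $t,t' \in T$ and $\gamma \in H_0$ reduced. Since $\Nc$, $\Ec$, and $\Phi$ are $T$-invariant, part (1) follows from Proposition~\ref{prop:contraction}. Let $k$ be the eigenvalue of $tt'$ on $v_0$. Since $\gamma^{-1}$ is also reduced, the same proposition gives $(\psi^{\pm1}u)_0 \geq 9k^{\pm1}u_0$ for $u \in \Nc$. Part (2) now follows by induction on $n$, because $\sigma\Ec \subset \Nc$ and $\sigma$ preserves both $u_0$ and $\Phi$.
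\end{proof}

Apply the lemma to $p = v_0+v_1+v_2$. As $\overline{A}$ preserves $\Phi$, no product as in Equation~\eqref{eq:normal_form} lies in $\overline{A}$ or near the identity. So $G = L *_A \overline{A}$ and $G$ is discrete. Its index two subgroup
\begin{align*}
G^\circ = L *_A \sigma L\sigma
\end{align*}
is torsion-free by Lemma~\ref{lem:L}.

The next lemma will be used to control the limit set. In contrast with Lemma~\ref{lem:ping_pong}, it applies to vectors outside $\Nc$.

\begin{lemma}\label{lem:finitely_many}
Suppose that $u_1>0$, $\pi(u) \in \interior F$, $Lu \subset \Bc$, and $(\psi u)_3 \leq 0$ for all $\psi \in L \setminus A$. Then $\psi u \in \Ec$ for all $\psi \in L$ outside finitely many cosets in $A \backslash L$.
\end{lemma}

\begin{proof}
Suppose instead that $\psi_nu \notin \Ec$, where the $\psi_n$ lie in distinct non-trivial cosets. Their images in $H$ lie in distinct cosets of $\ip{P}$. Apply Lemma~\ref{lem:words} part (3) and adjust the factors by $P$ so that each lies in $H_0$. After passing to a subsequence we obtain
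\begin{align*}
\psi_n \in T\gamma_nh^{l_n}\gamma_*,
\end{align*}
where $\gamma_n \in H_0$ is reduced, $\gamma_* \in H_0$, and either $\abs{l_n} \to \infty$, or $\nu(\gamma_n) \to \infty$ and $\gamma_*=1$. Put $z^{(n)} = h^{l_n}\gamma_*u$ and $M_n = z^{(n)}_0+z^{(n)}_2$. Then $z^{(n)} \in \Bc$, because $H_0 \subset TL$.

If $\abs{l_n} \to \infty$, then $m_3(z^{(n)})/M_n \to 0$. So for large $n$, Proposition~\ref{prop:contraction} applies to $z^{(n)}$ and gives $\psi_nu \in \Ec$. This is a contradiction.

In the other case, choose $c_1>0$ with $\pi(u)-c_1(v_0+v_2) \in F$. By Proposition~\ref{prop:contraction}, for $i \in \{0,2\}$ we have
\begin{align*}
\big(\gamma_nz^{(n)}\big)_i \geq c_1\big(\gamma_nh^{l_n}(v_0+v_2)\big)_i \geq c_2\,\mu(\gamma_n)M_n,
\end{align*}
where $c_2>0$ does not depend on $n$. So Equation~\eqref{eq:thin} holds for $\gamma_n$ and $z^{(n)}$ with a different constant. Since $\nu(\gamma_n) \to \infty$, Lemma~\ref{lem:domination} implies that $\abs{(\psi_nu)_j}/m_j(\psi_nu) \to 0$ for $j \geq 4$. Finally, $-(1+\delta)m_3(\psi_nu) \leq (\psi_nu)_3 \leq 0$ by Lemma~\ref{lem:F} and the hypothesis. Again $\psi_nu \in \Ec$ for large $n$.
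\end{proof}

\section{Reflections}\label{sec:reflections}

A linear form $\alpha$ and a vector $n$ with $\alpha(n)=-2$ define a reflection $u \mapsto u+\alpha(u)n$. We consider the pair $(\alpha,n)$ up to rescaling by positive numbers. The following is a special case of Vinberg's theorem~\cite{V71}, see also~\cite[Section 1.2]{DGKLM21}.

\begin{theorem}[Vinberg]\label{thm:Vinberg}
Consider finitely many reflections $r$, with data $(\alpha_r,n_r)$, such that $\Delta = \bigcap_r\{\alpha_r \geq 0\}$ has non-empty interior. Suppose that whenever $r \neq s$, the numbers $\alpha_r(n_s)$ and $\alpha_s(n_r)$ are both zero, or are positive with product $1$, or are positive with product at least $4$. Then the reflections are the standard generators of a Coxeter group $W$, in which $rs$ has order $2$, $3$, or $\infty$ respectively. For $\tau \in W$, the form $\alpha_r$ is non-negative on $\tau\Delta$ if $r\tau$ is longer than $\tau$, and non-positive on $\tau\Delta$ otherwise.
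\end{theorem}

Let $r_0$ and $r_1$ be the reflections with data
\begin{align*}
\alpha_0(u) &= u_0-u_3+u_2, & n_0 &= v_0+28v_3+25v_2, \\
\alpha_1(u) &= 2240u_0-155u_3+84u_2, & n_1 &= \tfrac2{45}(v_0+31v_3+30v_2).
\end{align*}
Define $r_i$ for all $i \in \Zb$ by $r_{i+2} = g_2r_ig_2^{-1}$, with data $(\alpha_i,n_i)$, and put $r_i' = \sigma r_i\sigma$. We call the $r_i$ and $r_i'$ the \emph{standard} reflections. Each $r_i$ commutes with $g_1$ and each $r_i'$ commutes with $g_2$. So $\overline{A}$ permutes the standard reflections by conjugation.

We will use two inequalities. First, $n_i \in K(0,3;0)$. In particular,
\begin{align}\label{eq:poles}
n_r \in \Nc \cap \sigma\Nc \quad \text{for every standard } r.
\end{align}
Second, if $u \in \Bc$ and $u_3 \leq m_3(u)/2$, then $u_3 \leq (u_0+4u_2)/10$, and so $\alpha_i(u) \geq \frac14\alpha_i(v_0)u_0$ for $i=0,1$. By $\overline{A}$-invariance, for every standard $r$,
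\begin{align}\label{eq:positive}
\alpha_r(u) \geq \tfrac14\alpha_r(v_0)u_0 \quad \text{when } u \in \Ec' \cup \sigma\Ec' \cup K(-\tfrac12,\tfrac12;\tfrac12).
\end{align}

Let $\Rc$ be the set of $G$-conjugates of standard reflections. We give $\omega r\omega^{-1}$ the data $(\alpha_r\circ\omega^{-1},\omega n_r)$. The next lemma shows in particular that this is well defined.

\begin{lemma}\label{lem:Cartan}
Let $r$ and $s$ be standard reflections.
\begin{enumerate}
\item If $\{r,s\}$ is $\{r_i,r_{i+1}\}$ or $\{r_i',r_{i+1}'\}$, then $\alpha_r(n_s) = \alpha_s(n_r) = 0$.
\item If $\{r,s\} = \{r_i,r_k'\}$ with $i$ and $k$ even, then $\alpha_r(n_s)$ and $\alpha_s(n_r)$ are positive with product $1$.
\item In all other cases with $r \neq s$, they are positive with product greater than $4$.
\item If $\omega \in G \setminus \overline{A}$, then $\alpha_r(\omega n_s)$ and $\alpha_s(\omega^{-1}n_r)$ are positive with product greater than $4$. In particular, $\omega s\omega^{-1} \neq r$.
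\end{enumerate}
\end{lemma}

\begin{proof}
On $V_0$ the element $g_2$ is a positive multiple of $\operatorname{diag}(1,16,32)$. The multiple cancels in the products, so we ignore it. Then
\begin{align*}
\alpha_0(g_2^kn_0) &= 1-28\cdot16^k+25\cdot32^k, \\
\alpha_1(g_2^kn_1) &= \tfrac2{45}\big(2240-4805\cdot16^k+2520\cdot32^k\big), \\
\alpha_0(g_2^kn_1) &= \tfrac2{45}\big(1-31\cdot16^k+30\cdot32^k\big), \\
\alpha_1(g_2^kn_0) &= 2240-4340\cdot16^k+2100\cdot32^k.
\end{align*}
The first expression is at least $353$ for $k \geq 1$ and at least $1/32$ for $k \leq -1$. The second exceeds $80$ for $k \neq 0$. The third vanishes for $k \in \{0,-1\}$ and exceeds $1/25$ otherwise. The fourth vanishes for $k \in \{0,1\}$ and exceeds $2000$ otherwise. This deals with the pairs $\{r_i,r_k\}$, and by symmetry with the pairs $\{r_i',r_k'\}$.

Let $q(r) = \alpha_r(v_0)\,(n_r)_0$. This equals $1$ for the standard reflections of even index and $4480/45>4$ for those of odd index. If $r=r_i$ and $s=r_k'$, then
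\begin{align*}
\alpha_r(n_s) = \alpha_r(v_0)(n_s)_0, \qquad \alpha_s(n_r) = \alpha_s(v_0)(n_r)_0.
\end{align*}
These are positive with product $q(r)q(s)$, which completes (1), (2), and (3).

For (4), Lemma~\ref{lem:ping_pong} and Equations~\eqref{eq:poles} and~\eqref{eq:positive} give
\begin{align*}
\alpha_r(\omega n_s) \geq \tfrac94k\,\alpha_r(v_0)(n_s)_0, \qquad \alpha_s(\omega^{-1}n_r) \geq \tfrac94k^{-1}\alpha_s(v_0)(n_r)_0.
\end{align*}
So the product is at least $\frac{81}{16}q(r)q(s)>4$.
\end{proof}

Define
\begin{align*}
W = \ip{\Rc}, \qquad \Gamma = \ip{W,G}, \qquad \Delta = \{u \in V : \alpha_r(u) \geq 0 \text{ for all } r \in \Rc\}.
\end{align*}
Then $G$ normalizes $W$ and preserves $\Delta$, and every element of $\Gamma$ has determinant $\pm1$.

\begin{proposition}\label{prop:Gamma}
The group $W$ is a Coxeter group with standard generating set $\Rc$, and $\Gamma = W \rtimes G$ is discrete. If $u \in \Delta$ and $\tau \in W$, then $\tau u-u$ is a non-negative combination of the vectors $n_r$, $r \in \Rc$.
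\end{proposition}

\begin{proof}
The cone $K(-\frac12,\frac12;\frac12)$ is a neighborhood of $p$. It lies in $\Delta$ by Lemma~\ref{lem:ping_pong} and Equation~\eqref{eq:positive}. So by Lemma~\ref{lem:Cartan}, Theorem~\ref{thm:Vinberg} applies to every finite subset of $\Rc$. This shows that $W$ is a Coxeter group. The last assertion follows by induction on the length of $\tau$, since $r\tau u = \tau u+\alpha_r(\tau u)n_r$.

If $\tau \neq 1$, then $\tau\Delta$ is disjoint from $\interior\Delta$. So $W \cap G$ is trivial, and every element of $\Gamma$ which is close to the identity lies in the discrete group $G$.
\end{proof}

We end this section with a description of the polygon $\Delta \cap V_0$.

\begin{lemma}\label{lem:polygon}
Suppose that $u \in V_0$ is non-zero, $\alpha_k(u) \geq 0$ for all $k$, and $\alpha_i(u)=0$. Then $u$ is a positive combination of $n_{i-1}$ and $n_{i+1}$. At most one other $\alpha_k$ vanishes at $u$, and then $k=i\pm1$.
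\end{lemma}

\begin{proof}
The independent vectors $n_{i-1},n_{i+1}$ span $V_0 \cap \ker\alpha_i$, so $u = sn_{i-1}+tn_{i+1}$. The inequalities $\alpha_{i\pm1}(u) \geq 0$ read $Bt \geq 2s$ and $B's \geq 2t$, where $B,B'>0$ and $BB'>4$. Hence $s,t>0$ and at least one of the two inequalities is strict. If $\abs{k-i} \geq 2$, then $\alpha_k$ is non-negative on $n_{i-1}$ and $n_{i+1}$, and positive on at least one of them.
\end{proof}

\section{Convex co-compactness}\label{sec:cc}

The goal of this section is the following.

\begin{theorem}\label{thm:cc}
There is a properly convex domain $\Omega \subset \Pb(V)$ containing $[p]$ such that $\Gamma$ embeds in $\Aut(\Omega)$ as a convex co-compact subgroup.
\end{theorem}

We first intersect all the translates of an explicit cone $\Dc$, and find a compact set $Y$ which meets every orbit of interest in this intersection. The domain is then built from a small neighborhood of $Y$. The last step is to show that its limit set lies in $\Pb(\Dc)$.

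\subsection{The cone $\Dc$}
Let $\Dc$ be the smallest closed convex cone containing $\Ec$, $\sigma\Ec$, and the vectors $n_r$ with $r$ standard. It is $\overline{A}$-invariant, and
\begin{align}\label{eq:D}
\Dc \subset K(-1-\delta,3;\delta)+\sigma K(-1-\delta,3;\delta) \subset K(-3,3;3).
\end{align}
By Lemma~\ref{lem:ping_pong}, $\Dc$ contains $Gp$ and contains $n_r$ for every $r \in \Rc$. So Proposition~\ref{prop:Gamma} gives
\begin{align}\label{eq:tau}
\tau u \in u+\Dc \quad \text{for all } \tau \in W \text{ and } u \in \Delta.
\end{align}

\begin{lemma}\label{lem:D}
Suppose that $u \in \Dc$ and $u_0,u_1,u_2>0$.
\begin{enumerate}
\item If $u_3 \leq -\kappa m_3(u)$, then $u \in K(-\frac32,0;\frac13)$.
\item If $u \in \Delta$, then the standard reflections fixing $u$ generate a finite group.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $u = z+z'$ as in Equation~\eqref{eq:D} and let $t = z'_0/u_0$. Since each $m_j$ is superadditive, $u_3 \geq -(1+\delta)m_3(u)$ and $\abs{u_j} \leq \delta m_j(u)$ for $j \geq 5$. Next, $m_3(z) \leq (1-t)^{1/5}m_3(u)$, so the hypothesis gives
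\begin{align*}
\kappa \leq (1+\delta)(1-t)^{1/5}+\delta.
\end{align*}
Hence $t \leq 60\delta<10^{-5}$, and $\abs{u_4} \leq (\delta+3t^{1/5})m_4(u) \leq m_4(u)/3$.

(2) By Lemma~\ref{lem:polygon} applied to $\pi(u)$, the $r_i$ fixing $u$ commute and there are at most two of them, with consecutive indices. The same is true of the $r_k'$. So it suffices to show that if $r=r_i$ and $s=r_k'$ both fix $u$, then $i$ and $k$ are even.

If not, then $\alpha_r(n_s)\alpha_s(n_r)>4$. So some positive combination $f$ of $\alpha_r$ and $\alpha_s$ is positive on both $n_r$ and $n_s$. Consider any other standard vector $n$. Both $\alpha_r(n)$ and $\alpha_s(n)$ are non-negative, and one of them equals $\alpha_r(v_0)$ or $\alpha_s(v_0)$ times the coordinate $(n)_0$. Together with Equation~\eqref{eq:positive}, this gives $c>0$ such that $f(z) \geq cz_0$ for all the generators $z$ of $\Dc$. Hence $f(u)>0$, which is a contradiction.
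\end{proof}

\begin{lemma}\label{lem:A_limits}
Suppose that $u \in \Delta \cap \Bc$ and $\pi(u),\pi(\sigma u) \in F$. If $a_n \in A$ and $\ell(a_nu) \to \infty$, then every limit point $z$ of $a_nu/\ell(a_nu)$ lies in $\Dc$.
\end{lemma}

\begin{proof}
The hypotheses on $u$ are closed and $A$-invariant, so they hold for $z$. Also $\Phi(z)=0$. If $z_0=0$, then $z$ is a non-negative combination of $v_1$ and $v_2$ by Observation~\ref{obs:weights}, and $z \in \Ec$. Otherwise, after applying $\sigma$ if necessary, $z_1=0$. Then $z \in V_0$, since $z \in \Bc$.

If $z_3 \leq 0$, then $z \in \Ec$ by Lemma~\ref{lem:F}. If $z_3>0$, then $z_0,z_2>0$. Each $\alpha_i$ is negative on $v_3$, and on any bounded part of the ray $z+\Rb_{\geq0}v_3$ all but finitely many $\alpha_i$ are positive. So the ray has a first point $z'$ at which some $\alpha_i$ vanishes. By Lemma~\ref{lem:polygon}, $z' \in \Dc$. Since $z$ lies on the segment from $z-z_3v_3 \in \Ec$ to $z'$, we have $z \in \Dc$.
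\end{proof}

\subsection{A compact fundamental set}
Define
\begin{align*}
\Kc = \bigcap_{\gamma \in \Gamma}\gamma\Dc, \qquad \Bc_\Gamma = \bigcap_{\gamma \in \Gamma}\gamma\Bc, \qquad Y = \{u \in \Kc : 1 = \ell(u) \leq \ell(\gamma u) \text{ for all } \gamma \in \Gamma\}.
\end{align*}
Then $Y$ is compact and $\sigma$-invariant.

\begin{observation}\label{obs:proper}
If $u \in \interior\Bc_\Gamma$, then $\ell(\gamma u) \to \infty$ as $\gamma \to \infty$ in $\Gamma$. So every $u \in \Kc \cap \interior\Bc_\Gamma$ has a translate in $\Rb_{>0}Y$. This applies in particular to $p$.
\end{observation}

\begin{proof}
There is $c>0$ such that $\gamma(u \pm cz) \in \Bc$ for all unit vectors $z$ and all $\gamma \in \Gamma$. Hence $\norm{\gamma}$ is bounded by a constant times $\ell(\gamma u)$. The first claim follows since $\Gamma$ is discrete and has determinants $\pm1$. By Lemma~\ref{lem:ping_pong} and Equation~\eqref{eq:tau}, $p \in \Kc$ and $K(-\frac12,\frac12;\frac12) \subset \Bc_\Gamma$.
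\end{proof}

\begin{lemma}\label{lem:Y}
Let $u \in Y$. Then $u \in \Delta$, $\Phi(u)>0$, and $\pi(u) \in \interior F$. Moreover, $u$ has a neighborhood which is mapped into $\Ec'$ by every $\psi \in L \setminus A$.
\end{lemma}

\begin{proof}
For $r \in \Rc$ we have $\ell(n_r)>0$ and $\ell(u) \leq \ell(ru) = \ell(u)+\alpha_r(u)\ell(n_r)$. So $u \in \Delta$. By Equation~\eqref{eq:CA},
\begin{align}\label{eq:Phi_lower}
\Phi(\gamma u) \geq 1/C_A \quad \text{for all } \gamma \in \Gamma.
\end{align}
If $\gamma \in H_0 \subset TL$, then $\gamma u \in \Bc$ and $\Phi_0(\gamma\pi(u))^{5/8}u_1^{3/8} = \Phi(\gamma u) \geq 1/C_A$. Since $\Theta = \ip{P}H_0$, Lemma~\ref{lem:F} part (3) implies that $\pi(u) \in \interior F$.

Now let $\psi \in L \setminus A$. If $\psi u$ were in $\Nc$, then Lemma~\ref{lem:ping_pong} and Equation~\eqref{eq:Phi_lower} would give
\begin{align*}
1 \geq \Phi(u) = \Phi(\psi^{-1}\psi u) \geq 2C_A\Phi(\psi u) \geq 2.
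\end{align*}
So $\psi u \in \Dc \setminus \Nc$, and by Lemma~\ref{lem:D},
\begin{align}\label{eq:margin}
(\psi u)_3 \leq -\kappa m_3(\psi u), \qquad \psi u \in K(-\tfrac32,0;\tfrac13).
\end{align}

It remains to perturb $u$, uniformly in $\psi$. Choose $c>0$ such that $\pi(u-cz) \in F$ and $u_1 \geq cz_1$ for all $z$ of norm at most one. For such $z$ we have $(\psi z)_i \leq c^{-1}(\psi u)_i$ for $i=0,1,2$. If in addition $z \in \Nc$, then $\psi z \in \Ec$, and so
\begin{align*}
\abs{(\psi z)_j} \leq 2m_j(\psi z) \leq 2c^{-1}m_j(\psi u) \quad \text{for all } j.
\end{align*}
As $\Nc$ contains a basis of $V$, there is $C$ independent of $\psi$ such that $\abs{(\psi z)_j} \leq C\norm{z}m_j(\psi u)$ for all $z \in V$ and all $j$. By Equation~\eqref{eq:margin}, $\psi(u+z) \in \Ec'$ whenever $\norm{z}$ is small.
\end{proof}

\subsection{The domain}
By Lemma~\ref{lem:Y} and Equation~\eqref{eq:D}, $Y$ has a $\sigma$-invariant open neighborhood $\Uc \subset \Bc$ such that every $u \in \Uc$ satisfies
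\begin{align*}
\Phi(u)>0, \qquad \pi(u) \in \interior F, \qquad (L \setminus A)\,u \subset \Ec'.
\end{align*}
Let $\omega$ be as in Equation~\eqref{eq:normal_form}. Since $\sigma\Ec' \subset \Nc$, Lemma~\ref{lem:ping_pong} gives
\begin{align}\label{eq:U}
\omega\,\Uc \subset \Ec' \cup \sigma\Ec', \qquad \text{and} \qquad \omega\,\Uc \subset \Ec \cup \sigma\Ec \ \text{ if } n \geq 2.
\end{align}
Hence $G\,\Uc \subset \Bc$, and by Equation~\eqref{eq:tau}, $\Gamma(\Uc \cap \Delta) \subset \Bc$.

Let $\widetilde\Omega$ be the interior of the convex cone generated by $\Gamma(\Uc \cap \Delta)$. It is $\Gamma$-invariant and contained in $\Bc_\Gamma$.

\begin{lemma}\label{lem:Y_inside}
$Y \subset \widetilde\Omega$.
\end{lemma}

\begin{proof}
Fix $u \in Y$ and let $\Rc_u$ be the set of standard reflections fixing $u$. By Lemma~\ref{lem:D} it generates a finite group $W_u$. By Equations~\eqref{eq:positive} and~\eqref{eq:U}, $\alpha_r \geq 0$ on $\Uc$ for every non-standard $r \in \Rc$. Since $u_0,u_1,u_2>0$, all but finitely many of the standard forms are positive on a fixed neighborhood of $u$. So $u$ has a $W_u$-invariant neighborhood $\Uc_u \subset \Uc$ on which $\alpha_r \geq 0$ for all $r \in \Rc \setminus \Rc_u$.

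In any $W_u$-orbit in $\Uc_u$, a point minimizing $\ell$ also satisfies $\alpha_r \geq 0$ for $r \in \Rc_u$. Thus $\Uc_u \subset W_u(\Uc \cap \Delta)$.
\end{proof}

So $\Omega = \Pb(\widetilde\Omega)$ is a non-empty properly convex domain. The group $\Gamma$ preserves the cone $\widetilde\Omega$ and has determinants $\pm1$, so it embeds discretely in $\Aut(\Omega)$. By Observation~\ref{obs:proper} and Lemma~\ref{lem:Y_inside}, the closed convex subset
\begin{align*}
\Cc = \Pb(\Kc \cap \widetilde\Omega) = \Gamma\cdot\Pb(Y)
\end{align*}
of $\Omega$ contains $[p]$ and has compact quotient.

\begin{lemma}\label{lem:limit_set}
$\Lc_\Omega(\Gamma) \subset \Pb(\Kc)$.
\end{lemma}

\begin{proof}
By invariance it is enough to show that $\Lc_\Omega(\Gamma) \subset \Pb(\Dc)$. Each point of $\widetilde\Omega$ is a finite positive combination of translates of points of $\Uc \cap \Delta$, and all these translates lie in $\Bc$. So by Observation~\ref{obs:proper} it suffices to prove the following: if $u \in \Uc \cap \Delta$, $\gamma_n \in \Gamma$, and $\ell(\gamma_nu) \to \infty$, then every limit point of $\gamma_nu/\ell(\gamma_nu)$ lies in $\Dc$.

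Write $\gamma_n = \tau_n\omega_n$ with $\tau_n \in W$ and $\omega_n \in G$. By Equation~\eqref{eq:tau}, $\gamma_nu \in \omega_nu+\Dc$. If $\ell(\omega_nu)$ is bounded, we are done. So we can assume that $\gamma_n = \omega_n$. By Equation~\eqref{eq:U}, we can also assume that no $\omega_n$ has more than one factor from $L \setminus A$. Since $\Dc$, $\Uc$, and $\Delta$ are $\sigma$-invariant, this reduces to the case $\omega_n \in L$.

Pass to a subsequence along which the cosets $A\omega_n$ are distinct or constant. If they are distinct, then $\omega_nu \in \Ec$ for large $n$ by Lemma~\ref{lem:finitely_many}. Otherwise $\omega_n = a_n\psi$ with $a_n \in A$ and $\psi \in L$, and we apply Lemma~\ref{lem:A_limits} to $\psi u$. Its hypotheses hold: $\psi u \in \Delta \cap \Bc$ and $\pi(\psi u) \in F$, while $\pi(\sigma\psi u) \in F$ follows from the choice of $\Uc$ when $\psi \in A$, and from $\psi u \in \Ec'$ and Lemma~\ref{lem:F} part (1) when $\psi \notin A$.
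\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cc}]
Let $x \in \Pb(\Kc) \cap \partial\Omega$ and choose $x_n \in \Cc$ converging to $x$ along the segment from $[p]$. Since $\Gamma$ acts co-compactly on $\Cc$, after passing to a subsequence there are $\gamma_n \in \Gamma$ and $y \in \Cc$ with $H_\Omega(\gamma_ny,x_n) \to 0$. Then $\gamma_ny \to x$. Together with Lemma~\ref{lem:limit_set}, this shows that
\begin{align*}
\Lc_\Omega(\Gamma) = \Pb(\Kc) \cap \partial\Omega.
\end{align*}
This set is compact, so $\Cc_\Omega(\Gamma)$ is a closed invariant subset of $\Cc$ and has compact quotient. It contains $[p]$, since the $A$-orbit of $[p]$ accumulates at $[v_0]$, $[v_1]$, and $[v_2]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:pf_of_main}

We first pass to a torsion-free subgroup. It has to contain all the conjugates of $L$, so that Lemma~\ref{lem:L} remains available.

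\begin{lemma}\label{lem:torsion_free}
$\Gamma$ has a torsion-free normal subgroup $\Lambda$ of finite index which contains $L$.
\end{lemma}

\begin{proof}
Let $\mathfrak{S}_3$ be the symmetric group. Define a map $\Rc \to \mathfrak{S}_3 \times \Zb/2$ as follows. The $G^\circ$-conjugates of $r_0$ go to $(1\,2)$, those of $r_0'$ go to $(2\,3)$, and those of $r_1$ and $r_1'$ go to the generator of $\Zb/2$. By Lemma~\ref{lem:Cartan} this is well defined and respects the Coxeter relations. The same lemma shows that every finite standard subgroup of $W$ is generated by at most two reflections, and that it injects. Each element of finite order in a Coxeter group is conjugate into a finite standard subgroup. So the kernel $W^\circ$ of the resulting homomorphism on $W$ is torsion-free.

The homomorphism extends to $\Gamma \to (\mathfrak{S}_3 \times \Zb/2) \rtimes \Zb/2$, where $G^\circ$ maps trivially and the image of $\sigma$ acts by conjugation by $(1\,3)$. The kernel $\Lambda = W^\circ \rtimes G^\circ$ is torsion-free, since both factors are.
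\end{proof}

A finite index subgroup has the same limit set, so $\Lambda \leq \Aut(\Omega)$ is convex co-compact by Theorem~\ref{thm:cc}. Now let $\Omega' \supset \Omega$ be a properly convex domain and let $\Lambda \leq \Lambda' \leq \Aut(\Omega')$ with $\Lambda'$ discrete.

\begin{lemma}\label{lem:centralizer}
If $Z = C_{\Lambda'}(g_1)$ is finitely generated, then $Z/\ip{g_1}$ is word hyperbolic.
\end{lemma}

\begin{proof}
The group $Z$ preserves the eigenspaces $V_0$ and $V_1$ of $g_1$. So it preserves the slice $\Omega'' = \Omega' \cap \Pb(V_0 \oplus V_1)$, which contains $[p]$. The projection $\pi(\Omega'') \subset \Pb(V_0)$ is a $Z$-invariant convex domain. It is properly convex, since its points are limits of points of $\Omega''$ under $g_1^{-n}$.

Suppose $z_n \in Z$ and the images of $z_n$ converge in $\PGL(V_0)$. After multiplying by powers of $g_1$ and passing to a subsequence, the $z_n$ converge in $\Aut(\Omega'')$. Then $z_n[p]$ converges in $\Omega'$, and so the sequence takes finitely many values. Thus $Z/\ip{g_1} \to \Aut(\pi(\Omega''))$ has finite kernel and discrete image.

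By Selberg's lemma, the image is virtually the fundamental group of a surface. It is finitely generated, and it contains the image of $H$, which has a non-Abelian free subgroup. So it is virtually a free group or a closed surface group of genus at least two.
\end{proof}

Suppose for a contradiction that $\Lambda'$ is $\CAT(0)$. Then its centralizers are finitely generated~\cite[Theorem 3.2]{R01}. Write $r=r_0$ and $r'=r_0'$. By Lemma~\ref{lem:Cartan}, $\rho = rr'$ has order three. For $k \in \Zb/3\Zb$ define
\begin{align*}
a_{2k} = \rho^kg_2^{-1}\rho^{-k}, \qquad a_{2k+1} = \rho^kg_1\rho^{-k}.
\end{align*}
These elements lie in $\Lambda$. We verify the hypotheses of Theorem~\ref{thm:hexagon} for $\Lambda'$ with $c=3/5$.

Since $r$ commutes with $g_1$ and $r'$ commutes with $g_2$,
\begin{align*}
(a_0,a_1,a_2) = (g_2^{-1},\,g_1,\,rg_2^{-1}r), \qquad (a_1^{-1},a_0^{-1},a_{-1}^{-1}) = \sigma(a_0,a_1,a_2)\sigma.
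\end{align*}
So up to inverting its members and reversing their order, each triple $(a_{i-1},a_i,a_{i+1})$ is conjugate in $\Gamma$ to $(a_0,a_1,a_2)$. The conjugates of $\Lambda'$ by $\Gamma$ satisfy the same assumptions as $\Lambda'$. It is therefore enough to consider $i=1$.

Both $a_0$ and $a_2$ commute with $a_1$, which gives condition (1). By Lemma~\ref{lem:centralizer}, $C_{\Lambda'}(g_1)/\ip{g_1}$ is word hyperbolic. Suppose $a_0^k = a_2^l$ in this quotient with $(k,l) \neq (0,0)$. Then $g_2^k$ and $rg_2^lr$ agree on $\Pb(V_0)$, so $k$ and $l$ are both non-zero and $r$ permutes the three eigenlines of $g_2$ in $V_0$. But $rv_0 = 2v_0+28v_3+25v_2$ is not an eigenvector. This proves condition (2). Finally, $C_{\Lambda'}(g_1)$ contains both $L$ and $rLr$. Applying Lemma~\ref{lem:L} to each of them gives condition (3).

So Theorem~\ref{thm:hexagon} implies that $\Lambda'$ is not $\CAT(0)$. This contradiction completes the proof of Theorem~\ref{thm:main}. \qed

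\subsection{Proof of Corollary~\ref{cor:Zariski}}
We use three results of Danciger--Gu\'eritaud--Kassel. First, convex co-compactness is stable under small deformations. Second, it is preserved when the lift preserving a convex cone is extended by a trivial representation~\cite[Theorem 1.16]{DGK17}. Third, suppose two convex co-compact subgroups of $\PGL_d(\Rb)$ are given, neither of which acts co-compactly on a properly convex domain. Then the first and some conjugate of the second generate a convex co-compact free product~\cite[Corollary 1.16]{DGK24}.

Fix $d \geq 55$. By the second result, $\Lambda$ is a convex co-compact subgroup of $\PGL_d(\Rb)$. Its cohomological dimension is at most $53$, so it does not act co-compactly on a domain in $\Pb(\Rb^d)$. By the first result, a generic small deformation of a non-Abelian Schottky subgroup of $\PO(d-1,1)$ is a Zariski dense convex co-compact free group $\Lambda_1$. By the third result, $\Lambda*\Lambda_1$ embeds in $\PGL_d(\Rb)$ as a Zariski dense convex co-compact subgroup. The centralizers of the elements $a_i$ in $\Lambda*\Lambda_1$ are their centralizers in $\Lambda$. So the argument above shows that $\Lambda*\Lambda_1$ is not $\CAT(0)$. \qed

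\end{document}
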